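\documentclass{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Multifractal rigidity]{Multifractal rigidity for analytic expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much of an expanding map can be recovered from one of its multifractal spectra. Let $T$ be a real-analytic expanding circle map in a certain $C^2$-open and dense set. We prove that an arbitrary analytic expanding circle map has the same Lyapunov spectrum as $T$ if and only if the two maps are finite covers of a common map. In a similar sense, the entropy spectrum of the Birkhoff averages of a typical analytic potential determines both the potential and the map. We also show that the Gauss map is determined by its Lyapunov spectrum within an explicit class of analytic maps with infinitely many branches.
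\end{abstract}

\maketitle

\section{Setting}

Let $T$ be an expanding map of the circle $\T=\R/\Z$ or of an interval, and let $\phi$ be a real function on its domain (a potential). Write $S_n\phi=\sum_{j=0}^{n-1}\phi\circ T^j$ and
\[
\Lambda_\phi(\alpha)=\Big\{x:\lim_{n\to\infty}\tfrac1nS_n\phi(x)=\alpha\Big\}.
\]
The \emph{entropy spectrum} of $\phi$ and the \emph{Lyapunov spectrum} of $T$ are the functions
\[
\cH_{T,\phi}(\alpha)=h_{\rm top}(\Lambda_\phi(\alpha)),\qquad L_T(\alpha)=\dim\Lambda_{\log|T'|}(\alpha).
\]
Here $h_{\rm top}$ is Bowen's entropy, $\dim$ is Hausdorff dimension, and both are $-\infty$ on the empty set.

The computation of such spectra goes back to Besicovitch \cite{Bes} and Eggleston \cite{Egg}. For finitely many branches it was carried out in \cite{Wei,BS,FLW,TV}, among other places. The Gauss map was treated in \cite{PW99,FLWW}, and Fan, Jordan, Liao and Rams \cite{FJLR} obtained a formula for general expanding maps with infinitely many full branches. The question of which functions occur as spectra is studied in \cite{HLT}.

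This paper is about the inverse problem: \emph{does the spectrum determine the system?} Barreira, Pesin and Schmeling \cite{BPS1,BPS2} posed this problem under the name of multifractal rigidity, and solved it for some piecewise linear systems with two branches. Pollicott and Weiss \cite{PW03} asked the corresponding question for the pressure function. They obtained positive results for generic locally constant potentials, and showed that rigidity fails for H\"older potentials in general. Further counterexamples are in \cite{BSar}. All the positive results that we know concern families with finitely many parameters.

More is known when the data consist of periodic orbits. The multipliers of all cycles, marked by their itineraries, determine an expanding circle map up to smooth conjugacy; see \cite{SS}. Drach and Kaloshin \cite{DK} prove a local rigidity theorem for unmarked multipliers, under additional assumptions. The Lyapunov spectrum retains only the exponential growth rates in the distribution of the multipliers, so it seems to contain much less. We will show that for typical analytic maps it nevertheless determines the map.

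By a \emph{circle map} we mean a $C^2$ covering $T:\T\to\T$ with $T'>1$. An \emph{analytic pair} $(T,\phi)$ consists of a real-analytic circle map and a real-analytic potential. A \emph{cycle} is a periodic orbit.

\begin{defn}\label{locked}
A potential $\phi$ is \emph{locked} for $T$ if there are a cycle $\cO$ and $c>0$ such that
\[
\sum_{x\in\cO'}(\beta-\phi(x))\geq c\quad\text{for every cycle }\cO'\neq\cO,
\]
where $\beta$ is the average of $\phi$ over $\cO$.
\end{defn}

For example, $\phi$ is locked if it attains its maximum only at a fixed point. The condition is a form of the stability of optimal periodic orbits studied in \cite{YH,Con}, and it is typical. We will deduce the following from theorems in \cite{HXY,HLMXZ}.

\begin{prop}\label{generic}
The circle maps $T$ for which $-\log T'$ is locked contain a $C^2$-open and dense set of circle maps. For every circle map, the locked potentials contain an open and dense subset of $C^1(\T)$.
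\end{prop}

We say that analytic circle maps $T$ and $\tilde T$ have a \emph{common factor} if there are an analytic self-map $R$ of a circle and analytic coverings $\pi,\tilde\pi$ of that circle with $\pi\circ T=R\circ\pi$ and $\tilde\pi\circ\tilde T=R\circ\tilde\pi$. Our main theorem is as follows.

\begin{thm}\label{main}
Let $T$ be an analytic circle map such that $-\log T'$ or $\log T'$ is locked, and let $\tilde T$ be any analytic circle map. Then $L_T=L_{\tilde T}$ if and only if $T$ and $\tilde T$ have a common factor.
\end{thm}

Nothing is assumed about $\tilde T$ beyond analyticity. In particular it need not be close to $T$. Common factors cannot be replaced by conjugacies, as we explain in Section 7.

For general potentials we need a similar relation. Two analytic pairs $(T,\phi)$ and $(\tilde T,\tilde\phi)$ are \emph{commensurable} if there are $q\geq1$, an analytic self-map $R$ of a circle, analytic coverings $\pi,\tilde\pi$ from that circle to $\T$, and an analytic function $Z$ such that
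\[
\pi\circ R=T^q\circ\pi,\qquad \tilde\pi\circ R=\tilde T^q\circ\tilde\pi,\qquad (S_q\phi)\circ\pi-(S_q\tilde\phi)\circ\tilde\pi=Z\circ R-Z.
\]

\begin{thm}\label{birkhoff}
Let $(T,\phi)$ be an analytic pair such that $\phi$ or $-\phi$ is locked, and let $(\tilde T,\tilde\phi)$ be any analytic pair. Then $\cH_{T,\phi}=\cH_{\tilde T,\tilde\phi}$ if and only if the two pairs are commensurable.
\end{thm}

The entropy spectrum is defined without reference to a smooth structure, and yet it determines the analytic structure of $T$ as well as the potential.

The method also applies to maps with infinitely many branches. Let $f:[1,\infty)\to(0,1]$ be an analytic bijection with $f'<0$ and $f''/f'$ bounded. Let $T$ be the map of $[0,1]$ with inverse branches $g_k(x)=f(k+x)$, $k\geq1$. We say that $T$ is of \emph{golden type} if there is an analytic coordinate $h$ on $[0,1]$ in which the maps $\gamma_k=h\circ g_k\circ h^{-1}$ satisfy
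\begin{equation}\label{golden}
\begin{gathered}
\gamma_1(y)=ry\ \text{ with }|r|<1,\qquad |\gamma_k'|<|r|\ \text{ for }k\geq2,\\
|\gamma_k'(0)|<|\gamma_2'(0)|\ \text{ for }k\geq3.
\end{gathered}
\end{equation}
Thus, once the first branch has been linearized, it is the least expanding branch, and at its fixed point the second branch comes next. The Gauss map, given by $f(x)=1/x$, is of golden type.

\begin{thm}\label{gauss}
A map of golden type which has the same Lyapunov spectrum as the Gauss map is analytically conjugate to the Gauss map.
\end{thm}

We do not know whether the locking assumption can be removed from Theorems \ref{main} and \ref{birkhoff}, or whether Theorem \ref{gauss} holds without \eqref{golden}.

The proofs examine the end of the spectrum, that is, the pressure at low temperature. There a typical orbit follows the optimal cycle and makes rare excursions away from it. The second term of the expansion of the pressure records the interaction between two excursions which are $n$ turns of the cycle apart, for every $n$. These interactions are the values of an analytic function along a geometric sequence, and the continuation of this function to the universal cover determines the system. The expansion is a version of the low density expansion of statistical mechanics. The first order behaviour of the pressure at low temperature is studied in \cite{BLL,KQ}. The idea of reading an analytic germ from orbits which accumulate on a homoclinic orbit is used for length and multiplier spectra in \cite{DKL,JX}. The difficulty here is that the excursions are not given separately, and that the pressure of the second system may have a very degenerate expansion. We deal with this by an algebraic independence result, Proposition \ref{indep}.

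Section 2 passes from spectra to pressure and studies the optimal measures. Section 3 contains our two tools, the expansion and the independence result. In Section 4 we derive Theorems \ref{main} and \ref{birkhoff} from a matching statement, which is proved in Section 5. Theorem \ref{gauss} is proved in Section 6. In Section 7 we prove Proposition \ref{generic} and give examples.

The following notation is used throughout.
\begin{itemize}
\item $N$ : the degree of a circle map.
\item $h(\mu)$, $\lambda(\mu)$ : entropy and Lyapunov exponent of an invariant measure $\mu$.
\item $\beta=\sup_\mu\int\phi\dd\mu$ and $V=\beta-\phi$.
\item $P(t)$ : the topological pressure of $-tV$.
\item $\theta\in(0,1)$ : a bound for the contraction of the inverse branches.
\item An \emph{exponential sum} : a finite sum $\sum a_je^{-tx_j}$ with real $a_j$ and $x_j$.
\item $O(\cdot)$ : a bound as $t\to+\infty$, unless another limit is indicated.
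\item A tilde marks the objects attached to the second system.
\end{itemize}

\section{Topological pressure and ground states}

We write $P_T(\phi)=\sup_\mu\{h(\mu)+\int\phi\dd\mu\}$, the supremum being over invariant probability measures with $\int\phi\dd\mu>-\infty$.

\begin{lem}\label{legendre}
For an analytic pair, the functions $\cH_{T,\phi}$ and $t\mapsto P_T(t\phi)$ determine each other. For a circle map or a map of golden type,
\[
P_T(-t\log|T'|)=\sup_{\alpha>0}\alpha\,(L_T(\alpha)-t).
\]
\end{lem}

\begin{proof}
By \cite{TV}, $\cH_{T,\phi}(\alpha)=\sup\{h(\mu):\int\phi\dd\mu=\alpha\}$. This function is concave and upper semicontinuous, and its Legendre transform is the pressure. Next,
\[
L_T(\alpha)=\lim_{\epsilon\to0}\sup\Big\{\frac{h(\mu)}{\lambda(\mu)}:|\lambda(\mu)-\alpha|<\epsilon\Big\}.
\]
For circle maps this follows from \cite{FLW}. For maps of golden type it is \cite[Theorem 1.1]{FJLR}, applied in the coordinate $h$, in which the map is uniformly expanding and has bounded distortion. The second assertion follows from this formula and the definition of pressure.
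\end{proof}

The function $t\mapsto P_T(t\phi)$ determines $\beta=\lim_{t\to+\infty}P_T(t\phi)/t$, and hence
\[
P(t)=P_T(t\phi)-t\beta\geq0.
\]
For a circle map it also determines $N=e^{P(0)}$.

An invariant measure with $\int V\dd\mu=0$ is called a \emph{ground state}. We use the Ma\~n\'e lemma (see \cite{CLT}): if $T$ is a circle map and $\phi$ is Lipschitz, then $V$ differs by a Lipschitz coboundary from a function $V^*\geq0$. The ground states are the invariant measures carried by $\{V^*=0\}$.

\begin{lem}\label{unique}
If a Lipschitz potential $\phi$ is locked for a circle map, then the measure on $\cO$ is the only ground state.
\end{lem}

\begin{proof}
Periodic measures are dense among invariant measures, so the measure on $\cO$ is a ground state. The support of any other ergodic ground state contains a recurrent point $x\notin\cO$, and $V^*$ vanishes on the orbit of $x$. If $T^nx$ is within a small distance $\epsilon$ of $x$, there is a point $y=T^ny$ with $\dist(T^jy,T^jx)\leq C\epsilon\theta^{n-j}$ for $0\leq j\leq n$. The cycle of $y$ is not $\cO$, and the sum of $V^*$ over it is at most $C'\epsilon$. This contradicts Definition \ref{locked}.
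\end{proof}

The next lemma gives the only information we will need about the ground states of the second system. Its proof uses an approximation by subshifts of finite type, in the spirit of \cite{BQ}.

\begin{lem}\label{finite}
If an analytic pair satisfies $P(t)=O(e^{-Et})$ for some $E>0$, then all its ground states are carried by a finite union of cycles.
\end{lem}

\begin{proof}
Code $T$ by the full shift on $N$ symbols. This does not change the pressure. Let $X$ be the subshift of sequences along whose forward orbit $V^*$ vanishes. Every ground state lifts to $X$. An invariant measure on $X$ has entropy at most $\inf_tP(t)=0$, so the number $k_n$ of words of length $n$ in $X$ is $e^{o(n)}$.

Let $X_n\supset X$ be the subshift of finite type with the same words of length $n+1$ as $X$. It is given by a graph with $k_n$ vertices, and $V^*\leq C\theta^n$ on $X_n$. Taking $t=n$ in the variational principle gives
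\[
h_{\rm top}(X_n)\leq P(n)+Cn\theta^n,
\]
which is exponentially small in $n$. If some vertex has two outgoing edges within its strongly connected component, it lies on two distinct first return loops of length at most $k_n$. Then $h_{\rm top}(X_n)\geq(\log2)/k_n$, which is impossible for large $n$. So for large $n$ every component which contains an edge is a single loop. Therefore $X_n$ carries only finitely many ergodic measures, all periodic.
\end{proof}

\section{Tools}

\subsection{Excursions}\label{exc}

Let $(T,\phi)$ be an analytic pair whose ground states are carried by a finite union $\cO$ of cycles. We take $\cO$ minimal, so that $V$ has sum zero over each of its cycles.

Choose periodic points outside $\cO$ very close to each $o\in\cO$ on both sides, and let $K$ be the union of their orbits. Let $U_o$ be the component of $\T\setminus K$ containing $o$, and $U=\bigcup_{o\in\cO}U_o$. Since $T(K)\subset K$, the image of $U_o$ under a branch of $T^{-n}$ is either contained in some $U_{o'}$ or disjoint from $U$. Let $g:U\to U$ be the branch of $T^{-1}$ which preserves $\cO$. There is an analytic function $w$ on $U$ with
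\[
V(gx)=w(x)-w(gx).
\]
Indeed, take $w(x)=w(o)+\sum_{j\geq1}(V(g^jx)-V(g^jo))$ on $U_o$, where the constants satisfy $w(o)-w(go)=V(go)$.

An \emph{excursion} $\tau$ is a branch $G_\tau:U_o\to U_{o'}$ of $T^{-n}$, $n\geq1$, which is not $g$ and satisfies $T^jG_\tau(U_o)\cap U=\emptyset$ for $0<j<n$. We write $|\tau|=n$, $o_\tau=o$ and $o^\tau=o'$. The point $y_\tau=G_\tau(o_\tau)$ is not in $\cO$. Define the \emph{energy} $E_\tau\in\R$ and the analytic function $u_\tau$ on $U_{o_\tau}$ by
\[
E_\tau+u_\tau(x)=S_{|\tau|}V(G_\tau x)-w(x)+w(G_\tau x),\qquad u_\tau(o_\tau)=0.
\]
Put $z=e^{-P(t)}\leq1$. We will use three facts, in which $C_0$ does not depend on $U$, $\tau$ or $t$.

\begin{enumerate}
\item[(F1)] On each $U_o$, the maps $u_\tau$ and $G_\tau$ are $C_0$-Lipschitz and $g^n$ is $C_0\theta^n$-Lipschitz.
\item[(F2)] $\sum_\tau e^{-t_0E_\tau}<\infty$ for some $t_0>0$.
\item[(F3)] For large $t$ there is a positive function $\psi$ on $U$, with $\log\psi$ being $C_0t$-Lipschitz on each $U_o$, such that for $x\in U_o$
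\begin{equation}\label{eigen}
\psi(x)=z\psi(gx)+\Psi(x),\qquad
\Psi(x)=\sum_{\tau:\,o_\tau=o}z^{|\tau|}e^{-t(E_\tau+u_\tau(x))}\psi(G_\tau x)>0.
\end{equation}
\end{enumerate}

Fact (F1) is bounded distortion. For (F2), note that an orbit segment of length $n$ outside $U$ has $V$-sum at least $c_Un-C_U$, with $c_U>0$. Otherwise a limit of empirical measures would be a ground state giving no mass to $U$. There are at most $N^n\#\cO$ excursions of length $n$, so (F2) follows.

For (F3), let $\psi_0>0$ be the leading eigenfunction of the transfer operator of $-tV$, so that $\psi_0(x)=z\sum_{Ty=x}e^{-tV(y)}\psi_0(y)$. Its logarithm is $Ct$-Lipschitz; see \cite{PU}. Iterate this equation, stopping each backward orbit when it returns to $U$. For large $t$, the contribution of the orbits which have not returned after $n$ steps tends to $0$ as $n\to\infty$, by the estimate used for (F2). We obtain \eqref{eigen} for $\psi=e^{tw}\psi_0$.

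By (F1) and (F3) there is $C_1\geq C_0$, independent of $U$, such that $\log\psi$ and $\log\Psi$ are $C_1t$-Lipschitz on each $U_o$. We set
\[
\kappa=C_1\max_o\diam U_o,
\]
which can be made as small as we like.

Write $\tau\to\tau'$ if $o_{\tau'}$ lies on the cycle of $o^\tau$. In that case let $p$ be the length of this cycle, and let $0\leq n_0<p$ satisfy $g^{n_0}o^\tau=o_{\tau'}$. The \emph{interactions} of the pair $(\tau,\tau')$ are the numbers
\[
\delta_n(\tau,\tau')=u_{\tau'}(g^{n_0+np}y_\tau),\qquad n\geq0.
\]
They are at most $\kappa$ in modulus and decay exponentially. Therefore
\[
F_{\tau\tau'}(t):=\sum_{n\geq0}\big(e^{-t\delta_n(\tau,\tau')}-1\big)=O(te^{\kappa t}).
\]

\begin{prop}\label{system}
Suppose that $P(t)=O(e^{-Et})$, where $E>0$ and $\kappa\leq E/10$. There is a finite set $\cE$ of excursions, containing those of least energy, with the following property. For large $t$ there are numbers $a_\tau>0$ such that for all $\tau\in\cE$
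\begin{equation}\label{sys}
P\,a_\tau=\sum_{\tau'\in\cE,\ \tau\to\tau'}\frac{e^{-tE_{\tau'}}}{p}\Big(1+P\,b_{\tau\tau'}+O(e^{-3Et/2})\Big)a_{\tau'}.
\end{equation}
Here $P=P(t)>0$ and $b_{\tau\tau'}=\frac p2-n_0-|\tau'|+pF_{\tau\tau'}(t)$.
\end{prop}

\begin{proof}
Applying \eqref{eigen} around a cycle gives $z<1$. Hence
\begin{equation}\label{series}
\psi(x)=\sum_{n\geq0}z^n\Psi(g^nx).
\end{equation}
If $o$ and $o'$ lie on the same cycle, of length $p$, this gives $\psi(o)\geq z^p(1-z^p)^{-1}\Psi(o')$. So $\Psi\leq CPe^{\kappa t}\psi(o)$ on $U_{o'}$, and the Lipschitz constant of $\Psi$ there is at most $CtPe^{\kappa t}\psi(o)$. Inserting this in \eqref{series} and using (F1), we find that $\log\psi$ has Lipschitz constant
\begin{equation}\label{lip}
O(tPe^{2\kappa t})
\end{equation}
on each $U_o$. This tends to $0$.

Put $a_\tau=\psi(y_\tau)$. By \eqref{lip},
\[
\psi(G_{\tau'}g^ny_\tau)=a_{\tau'}\big(1+O(tPe^{2\kappa t}\theta^n)\big)
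\]
whenever the left side is defined. So \eqref{series} at $x=y_\tau$ reads $a_\tau=\sum_{\tau\to\tau'}K_{\tau\tau'}a_{\tau'}$, with
\begin{align*}
K_{\tau\tau'}&=z^{|\tau'|}e^{-tE_{\tau'}}\sum_{n\geq0}z^{n_0+np}e^{-t\delta_n(\tau,\tau')}\big(1+O(tPe^{2\kappa t}\theta^n)\big)\\
&=z^{|\tau'|}e^{-tE_{\tau'}}\Big(\frac{z^{n_0}}{1-z^p}+F_{\tau\tau'}(t)+O(tPe^{3\kappa t})\Big),
\end{align*}
uniformly in $\tau$ and $\tau'$. In the second line we used $1-z^n\leq nP$ and the exponential decay of $\delta_n$. The bracket is asymptotic to $1/(pP)$.

For each pair $(o,o')$ joined by an excursion, let $E_{oo'}$ be the least energy of such an excursion. Let $\cE$ consist of the excursions $\tau$ with $E_\tau\leq E_{o_\tau o^\tau}+2E$. By (F2) this set is finite, and the sum of $e^{-tE_{\tau'}}$ over the remaining excursions from $o$ to $o'$ is $O(e^{-t(E_{oo'}+2E)})$. By \eqref{lip}, all $a_{\tau'}$ with $o^{\tau'}=o'$ are comparable. Thus restricting the sum to $\cE$ produces a relative error $O(e^{-2Et})$. For $\tau'\in\cE$ we expand
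\[
\frac{z^{|\tau'|+n_0}}{1-z^p}=\frac1{pP}\Big(1+\big(\tfrac p2-n_0-|\tau'|\big)P+O(P^2)\Big).
\]
Since $tP^2e^{3\kappa t}=O(e^{-3Et/2})$, we obtain \eqref{sys}.
\end{proof}

Let $E_*=\min_\tau E_\tau$. An excursion of energy $E_*$ will be called \emph{cheapest}.

\begin{cor}\label{expansion}
Suppose that $\cO$ is a single cycle of length $p$, that $E_*>0$ and that $\kappa\leq E_*/20$. There are $\eta,c_*>0$ and an exponential sum $A$ such that
\begin{align}
P(t)&=c_*e^{-E_*t}\big(1+O(e^{-\eta t})\big),\label{first}\\
P(t)&=A(t)+e^{-2E_*t}F_0(t)+O(e^{-(2E_*+\eta)t}),\label{second}
\end{align}
where $F_0=\frac1p\sum F_{\tau\tau'}$, the sum being over all pairs of cheapest excursions. The assumptions hold if $\phi$ is locked and $U$ is small.
\end{cor}

\begin{proof}
Taking suprema in \eqref{eigen} gives $1-z\leq\sum_\tau e^{-t(E_\tau-\kappa)}$. By (F2), Proposition \ref{system} applies with $E=E_*-\kappa$, and its error term is $O(e^{-7E_*t/5})$. Since there is one cycle, $\tau\to\tau'$ for all pairs. Put $v_\tau=e^{-tE_\tau}/p$ and $s=\sum_{\cE}v_\tau a_\tau$. Then \eqref{sys} gives
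\[
Pa_\tau=s\big(1+O(te^{-(E_*-2\kappa)t})\big).
\]
Now multiply \eqref{sys} by $v_\tau$, sum over $\tau$, substitute this estimate for $Pa_{\tau'}$, and divide by $s$. The result is
\[
P=\sum_{\tau\in\cE}v_\tau+\sum_{\tau,\tau'\in\cE}v_\tau v_{\tau'}b_{\tau\tau'}+O(e^{-12E_*t/5}).
\]
This gives \eqref{first}. Suppose that $E_\tau+E_{\tau'}=2E_*+\epsilon$ with $\epsilon>0$. Apart from the finitely many terms with $|\delta_n|>\epsilon/2$, the series $F_{\tau\tau'}$ is $O(te^{\epsilon t/2})$. So such a pair contributes an exponential sum and an admissible error. This proves \eqref{second}.

Finally let $\phi$ be locked. By Lemma \ref{unique}, $\cO$ is a single cycle. Given $\tau$, take large $n$ with $g^no^\tau=o_\tau$. The map $g^n\circ G_\tau$ has a fixed point $x_n\notin\cO$, and $x_n\to o_\tau$. We have $S_{n+|\tau|}V(x_n)=E_\tau+u_\tau(x_n)$, and this is at least the constant $c$ of Definition \ref{locked}. Hence $E_*\geq c$ for every $U$, and it suffices to take $\kappa\leq c/20$.
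\end{proof}

\subsection{Sums with accumulating exponents}

Let $\cN$ be the space of signed atomic measures $\nu$ on $\R\setminus\{0\}$ such that the atoms form a bounded set which can accumulate only at $0$, and $\int|x|\dd|\nu|<\infty$. For $\nu\in\cN$ put
\[
F_\nu(t)=\int(e^{-tx}-1)\dd\nu(x).
\]
This is the Laplace transform of the compactly supported distribution $\bar\nu:\varphi\mapsto\int(\varphi-\varphi(0))\dd\nu$. Each $F_{\tau\tau'}$ has this form. If $\nu$ has finitely many atoms, then $F_\nu$ is an exponential sum. We call $\nu_1,\dots,\nu_m\in\cN$ \emph{independent} if every nontrivial linear combination of them has infinitely many atoms. This property is not affected by removing finitely many atoms.

In the next lemma, polynomials in distributions are formed using convolution, and $\mathbf e_x$ is the unit mass at $x$.

\begin{lem}\label{topdegree}
Let $\nu_1,\dots,\nu_m$ be independent. Let $X\subset\R$ be a finite set containing $0$, and let $R_x$, $x\in X$, be real polynomials of degree at most $d$. If
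\[
\Delta=\sum_{x\in X}\mathbf e_x*R_x(\bar\nu_1,\dots,\bar\nu_m)
\]
vanishes in a neighbourhood of $0$, then the homogeneous part of degree $d$ of $R_0$ is zero.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. Let $R_x^+$ denote the part of degree $d$ of $R_x$, and let $Y$ be the set of all atoms of the $\nu_i$. For $x\neq0$ the set $x+Y$ does not accumulate at $0$. So every sufficiently small $y\neq0$ has the following properties: $\Delta$ vanishes near $y$, $y\notin X$, and $y\notin x+Y$ for $x\in X\setminus\{0\}$.

Fix such a $y$, and choose $\epsilon>0$ with $d\epsilon<\dist(y,X)$. Write $\bar\nu_i=\sigma_i+\bar\nu_i'$, where $\nu_i'$ is the restriction of $\nu_i$ to $(-\epsilon,\epsilon)$. Then $\sigma_i$ is a finitely supported measure on $Y\cup\{0\}$, and $\sigma_i(\{y\})=\nu_i(\{y\})$.

Expand $\Delta$ as a finite sum of translates of polynomials in $\bar\nu'=(\bar\nu_1',\dots,\bar\nu_m')$. The terms of degree $d$ are $\mathbf e_x*R_x^+(\bar\nu')$. They are supported within $d\epsilon$ of $X$, so they vanish near $y$. Among the terms of degree $d-1$, the coefficient of $\mathbf e_y$ is
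\[
\sum_{i=1}^m\nu_i(\{y\})\,\partial_iR_0^+,
\]
by the choice of $y$. The inductive hypothesis, applied to the $\nu_i'$ at the point $y$, shows that this polynomial is zero. By independence, the vectors $(\nu_i(\{y\}))_{i\leq m}$ with $y$ small span $\R^m$. Hence all $\partial_iR_0^+$ vanish, and $R_0^+=0$.
\end{proof}

For a nonzero polynomial $R(Y_1,\dots,Y_m)$ whose coefficients are exponential sums, let $v(R)$ be the least $x$ such that $e^{-tx}$ occurs in one of the coefficients.

\begin{prop}\label{indep}
Let $\nu_1,\dots,\nu_m$ be independent and supported in $[-\epsilon,\epsilon]$. Let $R$ be as above, of degree at most $d$, where $d\geq1$, and put $\varrho(t)=R(F_{\nu_1}(t),\dots,F_{\nu_m}(t))$. Then
\begin{enumerate}
\item $\varrho(t)=O(t^de^{-(v(R)-d\epsilon)t})$;
\item $\varrho(t)$ is not $O(e^{-bt})$ for any $b>v(R)+2d^2\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion follows from $F_{\nu_i}(t)=O(te^{\epsilon t})$. For the second, note that $\varrho$ is the Laplace transform of a compactly supported distribution $\Delta$. Suppose that $\varrho(t)=O(e^{-bt})$. For large $k$, the function $e^{bt}\varrho(t)(1+t)^{-k}$ is of exponential type in the right half-plane and is bounded on the imaginary axis and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded in the half-plane. By the Paley--Wiener theorem $\Delta$ is then supported in $[b,\infty)$.

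It remains to find a point of the support not exceeding $v(R)+2d^2\epsilon$. Let $v_j$ be the value of $v$ on the part of degree $j$ of $R$, with $v_j=\infty$ if this part is zero. Choose $j$ minimizing $v_j-2dj\epsilon$. Then $v_j\leq v(R)+2d^2\epsilon$. For $j'>j$ we have $v_{j'}\geq v_j+2d\epsilon$, so the terms of degree $j'$ in $\Delta$ are supported in $[v_j+d\epsilon,\infty)$. Lemma \ref{topdegree}, applied at the point $v_j$ to the terms of degree at most $j$, shows that $v_j$ is in the support of $\Delta$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{birkhoff}}

The ``if'' parts are easy. If $\pi\circ T=R\circ\pi$, then $\log T'$ and $\log|R'|\circ\pi$ differ by a coboundary. So the level sets for $T$ are the preimages of those for $R$, and they have the same dimensions. For commensurable pairs, the pressure functions agree because finite-to-one factor maps preserve pressure and $P_{T^q}(tS_q\phi)=qP_T(t\phi)$. Then Lemma \ref{legendre} applies.

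For the converse we use Lemma \ref{legendre}, with $\phi=\pm\log T'$ in the case of Theorem \ref{main}. After changing the signs of both potentials if necessary, we are in the following situation for the rest of this section and the next:
\begin{equation}\label{standing}
\phi\text{ is locked for }T,\quad\text{and}\quad P_T(t\phi)=P_{\tilde T}(t\tilde\phi)\ \text{ for all }t\in\R.
\end{equation}
The two systems then have the same $N$, $\beta$ and $P$. Fix $U$ as in Corollary \ref{expansion}. Since $P$ decays exponentially, Lemma \ref{finite} shows that Section \ref{exc} also applies to the second system, whose set $\tilde\cO$ may consist of several cycles.

\begin{prop}\label{match}
If $\tilde U$ is small enough, there is a finite set of pairs of excursions of $\tilde T$ with the following property. For any cheapest excursions $\tau,\tau'$ of $T$, all but finitely many of the nonzero numbers $\delta_n(\tau,\tau')$ are interactions of pairs in this set.
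\end{prop}

We postpone the proof to Section 5, and show here how the theorems follow.

Each of $T$ and $\tilde T$ is topologically conjugate to $x\mapsto Nx$. We use these conjugacies as coordinates. Thus both maps become $x\mapsto Nx$, and $\T$ and $\R$ carry two analytic structures. Objects without a tilde are analytic for the first structure, and objects with a tilde for the second. Periodic points are now rational.

Let $q$ be a multiple of the lengths of all cycles in $\cO$ and $\tilde\cO$, and put $M=N^q$. For $o\in\R$ lying over a point of $\cO$, define
\[
V_o(x)=S_qV(o+x),\qquad w_o(x)=\sum_{j\geq1}V_o(M^{-j}x).
\]
The series converges because $V_o(0)=0$, and
\begin{equation}\label{cohom}
w_o(Mx)-w_o(x)=V_o(x).
\end{equation}
Near $o$, the function $o+x\mapsto w_o(x)$ differs from $w$ by a constant. By \eqref{cohom} it is analytic on all of $\R$.

\begin{lem}\label{global}
Let $\tau$ be an excursion and let $o\in\R$ lie over $o_\tau$. There is $b\neq0$, with $o+b$ lying over $\cO$, such that
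\begin{equation}\label{uform}
u_\tau(o+x)=w_{o+b}(x-b)-w_o(x)+\mathrm{const}
\end{equation}
for small $x$. In particular $u_\tau$ extends analytically to $\R$. The same holds for $\tilde T$. For the locked system, $u_\tau$ is not constant.
\end{lem}

\begin{proof}
Follow the backward orbit of $o+x$ given by $G_\tau$, and continue it by $g$ until its length is a multiple $qj$ of $q$. It ends at a point $o'+s$, where $o'\in\cO$ and $s$ is small. Put $b=x-M^js$. This does not depend on $x$, and $o+b$ lies over $o'$. After $qi$ steps, $i\leq j$, the orbit is at $o+b+M^{-i}(x-b)$ modulo $1$. If $b=0$, this is the orbit given by $g$ alone, so $b\neq0$. Appending steps by $g$ does not change the expression defining $E_\tau+u_\tau$. This expression therefore equals
\[
\sum_{i=1}^jV_{o+b}(M^{-i}(x-b))+w_{o+b}(M^{-j}(x-b))-w_o(x)+\mathrm{const},
\]
which is \eqref{uform}.

Suppose that $u_\tau$ is constant. Since $V_{o+b}(x-b)=V_o(x)$, equation \eqref{cohom} for $o$ and for $o+b$ gives $w_o(Mx-(M-1)b)=w_o(Mx)$. So $w_o$ is periodic, hence bounded. By \eqref{cohom} the Birkhoff sums of $V$ are bounded, so $V$ has sum zero over every cycle. This is impossible when $\phi$ is locked.
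\end{proof}

Let $\cL$ be the space of signed measures on $\R$ which are limits, in the norm $\sup_x|\sigma|([x,x+1])$, of periodic measures whose periods are powers of $N$. We recall some elementary facts about these almost periodic measures. For $\sigma\in\cL$ the Bohr coefficients
\[
\hat\sigma(\xi)=\lim_{X\to\infty}\frac1X\int_0^Xe^{-2\pi i\xi x}\dd\sigma(x)
\]
exist, and can also be computed on the negative half-line. They vanish unless $\xi\in\Z[1/N]$, and they determine $\sigma$. Moreover $|\sigma|\in\cL$, and $|\sigma|$ has positive mean unless $\sigma=0$.

The function $V_o(M^{-j}x)$ has period $M^j$. Its variation on a unit interval is at most $C\theta^j$, because $V$ is Lipschitz in the original coordinate. Hence $\mathrm dw_o\in\cL$, and $\mathrm dw_o$ has mean zero. By \eqref{uform} the same is true of $\mathrm du_\tau$.

\begin{lem}\label{affine}
There are excursions $\tau$ of $T$ and $\tilde\tau$ of $\tilde T$, points $o,\tilde o\in\R$ over their starting points, and $c\in\Q\setminus\{0\}$, such that
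\[
\Theta(o+x)=\tilde o+cx
\]
is an analytic diffeomorphism from the first structure on $\R$ to the second, and $u_\tau=\tilde u_{\tilde\tau}\circ\Theta$.
\end{lem}

\begin{proof}
Let $\tau$ be a cheapest excursion and let $p$ be the length of $\cO$. The lift of $T^p$ fixing $o$ is an expanding analytic diffeomorphism of $\R$. So there is a global analytic coordinate $y$, vanishing at $o$, in which its inverse is $y\mapsto ry$ with $0<r<1$. Let $u(y)$ denote $u_\tau$ in this coordinate. As $y_\tau\notin\cO$, we can scale the coordinate so that $\delta_n(\tau,\tau)=u(r^n)$. By Lemma \ref{global}, $u(y)=ay^k+O(y^{k+1})$ as $y\to0$, with $a\neq0$ and $k\geq1$. In the same way, each sequence of interactions of $\tilde T$ has the form $\tilde u(\tilde r^n)$, where $\tilde u$ is the function $\tilde u_{\tilde\tau}$ of an excursion, written in a coordinate which linearizes $\tilde T^{\tilde p}$ at its starting point $\tilde o$.

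By Proposition \ref{match}, for one such sequence and for all $n$ in a set $I$ of positive upper density,
\[
u(r^n)=\tilde u(\tilde r^{\,n'})\neq0,
\]
where $n'=n'(n)\to\infty$. Write $\tilde u(y)=\tilde ay^{\tilde k}+O(y^{\tilde k+1})$ with $\tilde a\neq0$. Then $r^{kn}/\tilde r^{\,\tilde kn'}\to\tilde a/a$ along $I$. There is $d\geq1$ such that $n$ and $n+d$ both belong to $I$ for infinitely many $n$. Comparing the ratios at $n$ and $n+d$ shows that $r^{kd}=\tilde r^{\,\tilde kd'}$ for some integer $d'\geq1$. So the ratios lie in a discrete subgroup of $(0,\infty)$, and they are eventually constant. Hence there is $B>0$ such that
\[
u(y)=\tilde u(By^{k/\tilde k})
\]
for a sequence of positive $y$ tending to $0$. Both sides are analytic functions of $y^{1/\tilde k}$, so this holds for all $y>0$.

The map $y\mapsto By^{k/\tilde k}$ is an analytic diffeomorphism of open half-lines, and it conjugates multiplication by $r^{-d}$ to multiplication by $\tilde r^{-d'}$. In the topological coordinates it takes the form $o+x\mapsto\tilde o+J(x)$, where $x$ ranges over a half-line, $J$ is monotone, and
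\begin{equation}\label{selfsim}
J(N^{pd}x)=N^{\tilde pd'}J(x).
\end{equation}
The variation of $u_\tau$ between $o$ and $o+x$ equals the variation of $\tilde u_{\tilde\tau}$ between $\tilde o$ and $\tilde o+J(x)$. Both $|\mathrm du_\tau|$ and $|\mathrm d\tilde u_{\tilde\tau}|$ have positive means. Therefore $J(x)/x$ tends to a limit $c\neq0$ as $|x|\to\infty$. By \eqref{selfsim} this forces $pd=\tilde pd'$, and then $J(x)=cx$ identically.

The measure $\mathrm du_\tau$ has a nonzero Bohr coefficient at some $\xi\neq0$. Computing it on our half-line, we see that $\mathrm d\tilde u_{\tilde\tau}$ has a nonzero coefficient at $\xi/c$. Both frequencies are rational, so $c=\tilde m/m$ with nonzero integers $m,\tilde m$. Thus $\Theta(x+m)=\Theta(x)+\tilde m$. Integer translations are analytic for both structures, and $\Theta$ is an analytic diffeomorphism on a half-line. It is therefore one on all of $\R$, and the identity $u_\tau=\tilde u_{\tilde\tau}\circ\Theta$ extends by analyticity.
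\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Transport $\tilde T$ by $\Theta^{-1}$. The following maps of $\R$ are then analytic diffeomorphisms for the first structure: the translations by $1$ and by $1/c$, the lift $x\mapsto Nx$ of $T$, and the transported lift $x\mapsto Nx+a$ of $\tilde T$. Here $a\in\Q$, since $o$, $\tilde o$ and $c$ are rational. Composing one lift with the inverse of the other, we see that the translation by $a$ is analytic too. The numbers $1$, $1/c$ and $a$ generate a group $\frac1k\Z$. Hence $\R/\frac1k\Z$ is an analytic circle, on which both lifts induce the same analytic map $R$. The projections from $\R/\Z$ and $\R/c^{-1}\Z$ make $R$ a common factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{birkhoff}]
Write $c=\tilde m/m$, and put $\pi(x)=o+mx$ and $\tilde\pi(x)=\tilde o+\tilde mx$. By Lemma \ref{affine}, these coverings pull the two analytic structures back to the same structure on $\R/\Z$. They semiconjugate $R(x)=Mx$ to $T^q$ and $\tilde T^q$. It remains to compare the potentials.

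Let $\hat V_o(\xi)$ be the Fourier coefficients of $V_o$, extended by $0$ to non-integer $\xi$. They are $O(1/|\xi|)$ as $|\xi|\to\infty$, since $V_o$ has bounded variation. For $\xi\neq0$ put
\[
\Phi_o(\xi)=\sum_{j\in\Z}\hat V_o(M^j\xi),\qquad\text{so that}\qquad\Phi_o(M\xi)=\Phi_o(\xi).
\]
For $\xi\notin\Z$, the Bohr coefficient of $\mathrm dw_o$ at $\xi$ is $2\pi i\xi\,\Phi_o(\xi)$. We take Bohr coefficients in the identity $u_\tau(o+x)=\tilde u_{\tilde\tau}(\tilde o+cx)$ and use \eqref{uform}. For fixed $\xi\neq0$, and $s=M^{-j}$ with $j$ large, the coefficients at $s\xi$ give
\[
\Phi_{o+b}(\xi)e^{-2\pi ib\xi s}-\Phi_o(\xi)=\tilde\Phi_{\tilde o+\tilde b}(\xi/c)e^{-2\pi i\tilde b\xi s/c}-\tilde\Phi_{\tilde o}(\xi/c).
\]
Both sides are analytic in $s$, so this holds for all $s$. Since $b$ and $\tilde b$ are nonzero, the constant terms agree:
\begin{equation}\label{invariants}
\Phi_o(\xi)=\tilde\Phi_{\tilde o}(\xi/c)\qquad(\xi\neq0).
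\end{equation}

Put $W(x)=w_o(mx)-\tilde w_{\tilde o}(\tilde mx)$. Then $\mathrm dW\in\cL$, and by \eqref{invariants} its Bohr coefficients vanish outside $\Z$. So $\mathrm dW$ has period $1$, and $W(x+1)-W(x)$ is a constant $C$. By \eqref{cohom},
\[
W(Mx)-W(x)=S_qV(\pi x)-S_q\tilde V(\tilde\pi x).
\]
The right side has period $1$, so $(M-1)C=0$. Thus $W$ is an analytic function on the circle. As $\beta=\tilde\beta$, the pairs are commensurable, with $Z=-W$.
\end{proof}

\section{Proof of Proposition \ref{match}}

Let $E_*$, $c_*$, $\eta$, $A$ and $F_0$ be given by Corollary \ref{expansion} for the locked system. We may assume that $\eta<E_*/10$. Choose $\tilde U$ so small that $\tilde\kappa<\eta/2$, and apply Proposition \ref{system} to the second system with $E=E_*$. This gives a finite set $\tilde\cE$ of excursions. We will show that the pairs $\sigma\to\sigma'$ in $\tilde\cE$ have the required property.

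The first step is to make the pressure an approximate eigenvalue of an explicit matrix. By \eqref{first},
\[
P\,\tilde b_{\sigma\sigma'}=c_*e^{-E_*t}\,\tilde b_{\sigma\sigma'}+O(e^{-(E_*+\eta/3)t}).
\]
Define a matrix $\mathsf M(t)$, indexed by $\tilde\cE$, by
\[
\mathsf M_{\sigma\sigma'}(t)=\frac{e^{-t\tilde E_{\sigma'}}}{\tilde p}\big(1+c_*e^{-E_*t}\,\tilde b_{\sigma\sigma'}\big)\quad\text{if }\sigma\to\sigma',
\]
and $\mathsf M_{\sigma\sigma'}=0$ otherwise. Here $\tilde p$ is the length of the cycle of $\tilde o^{\,\sigma}$. For large $t$ this matrix is nonnegative, and \eqref{sys} provides a positive vector $a$ with
\[
(\mathsf Ma)_\sigma=P\,a_\sigma\big(1+O(e^{-(E_*+\eta/3)t})\big).
\]
The spectral radius $\rho(t)$ of a nonnegative matrix is an eigenvalue, and it lies between the least and the greatest of the ratios $(\mathsf Ma)_\sigma/a_\sigma$. Together with \eqref{second}, this gives
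\begin{equation}\label{root}
\rho(t)=X_0(t)+O(e^{-(2E_*+\eta/3)t}),\qquad X_0(t)=A(t)+e^{-2E_*t}F_0(t).
\end{equation}

We have $F_0=F_{\nu_0}$, where $\nu_0\in\cN$ is a positive measure whose atoms are the nonzero interactions of cheapest excursions of $T$. Likewise $\tilde F_{\sigma\sigma'}=F_{\nu_{\sigma\sigma'}}$. Among the measures $\nu_{\sigma\sigma'}$ choose a maximal independent family $\nu_1,\dots,\nu_m$. If $\nu_0,\nu_1,\dots,\nu_m$ are not independent, then $\nu_0$ is a linear combination of $\nu_1,\dots,\nu_m$ up to finitely many atoms, and the proposition follows. So we assume that they are independent, and seek a contradiction.

Let $d=\#\tilde\cE$ and $\epsilon=\eta/(20d^2)$. Let $F_i'$, $0\leq i\leq m$, be the function attached to the restriction of $\nu_i$ to $[-\epsilon,\epsilon]$. The function $X_0$ and the entries of $\mathsf M$ are affine functions of $F'=(F_0',\dots,F_m')$, with exponential sums as coefficients. The variable $F_0'$ occurs only in $X_0$, with coefficient $e^{-2E_*t}$. Let $Q(X)=\det(X\,\mathrm{Id}-\mathsf M(t))$. It follows that there is a nonzero polynomial $R(Y_0,\dots,Y_m)$ of degree at most $d$, with exponential sums as coefficients, such that
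\[
(\partial_0^kR)(F')=e^{-2kE_*t}\,Q^{(k)}(X_0)\qquad(k\geq0).
\]
Expand the equation $Q(\rho)=0$ about $X_0$ and use \eqref{root}. This gives
\[
|R(F')|\leq C\sum_{k=1}^de^{-k\eta t/3}\,|(\partial_0^kR)(F')|.
\]
Since $v(\partial_0^kR)\geq v(R)$, part (1) of Proposition \ref{indep} yields
\[
R(F')=O\big(t^de^{-(v(R)-d\epsilon+\eta/3)t}\big)=O\big(e^{-(v(R)+\eta/4)t}\big).
\]
But $\eta/4>2d^2\epsilon$, so this contradicts part (2) of the same proposition. The proof of Proposition \ref{match}, and with it the proofs of Theorems \ref{main} and \ref{birkhoff}, are complete. \qed

\section{Proof of Theorem \ref{gauss}}

We first check that Section \ref{exc} applies to a map $T$ of golden type, with $\phi=-\log|T'|$ computed in the coordinate $h$. We have $\beta=\log|r|$. At the point $\gamma_k(y)$ the function $V$ takes the value
\[
V_k(y)=\log|r|-\log|\gamma_k'(y)|.
\]
Thus $V_1=0$ and $V_k>0$ for $k\geq2$. Since $f''/f'$ is bounded, the $V_k$ are uniformly Lipschitz and $\sum_k\sup e^{-V_k}<\infty$. It follows that $\sum_{k\geq2}\sup e^{-tV_k}\to0$ as $t\to+\infty$.

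Take $\cO=\{0\}$, $g=\gamma_1$, $w=0$ and $U=\gamma_1^L(h[0,1])$ with $L$ large. An excursion is now a sequence of digits, applied in order, which begins with a digit $k\geq2$ and ends as soon as $L$ consecutive digits $1$ have occurred. Fact (F1) is clear. Each digit $k\geq2$ of an excursion is followed by at most $L$ digits $1$, so the last limit gives (F2) by summing a geometric series. Fact (F3) follows as before from the existence of the leading eigenfunction, for which see \cite{MU}. Proposition \ref{system} and the expansions in Corollary \ref{expansion} were derived from (F1)--(F3) alone.

By \eqref{golden} there is exactly one cheapest excursion, namely the digit $2$ followed by $L$ digits $1$. So $E_*=V_2(0)>0$, and \eqref{first} and \eqref{second} hold with $F_0=\sum_n(e^{-t\delta_n}-1)$, where
\[
\delta_n=u(r^{n+L}\gamma_2(0)),\qquad u=V_2-V_2(0),\qquad\gamma_2(0)\neq0.
\]

For the Gauss map, put $\omega=(\sqrt5-1)/2$ and $h(x)=(x-\omega)/(1+\omega x)$. A direct computation gives
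\[
r=-\omega^2,\qquad V_k(h(x))=2\log\frac{k+\omega+x}{1+\omega+x}.
\]
So the Gauss map is of golden type, $\gamma_2$ is a M\"obius map, and $u$ has a simple zero at $0$.

Now let $\tilde T$ be of golden type, with the same Lyapunov spectrum as the Gauss map. By Lemma \ref{legendre} the pressure functions agree. Hence $\tilde r=r$, both numbers being negative, and $\tilde E_*=E_*$ by \eqref{first}. Subtracting the two expansions \eqref{second} gives
\[
A(t)-\tilde A(t)+e^{-2E_*t}(F_0(t)-\tilde F_0(t))=O(e^{-(2E_*+\eta)t})
\]
for some $\eta>0$. Write $F_0-\tilde F_0=F_\nu$. If $\nu$ had infinitely many atoms, we could move those outside $[-\eta/4,\eta/4]$ into the exponential sum, and we would contradict Proposition \ref{indep}(2) with $m=d=1$. So the sequences $(\delta_n)$ and $(\tilde\delta_n)$ have the same nonzero terms, counted with multiplicity, with finitely many exceptions.

If $\tilde u$ has a zero of order $k$ at $0$, the number of terms with $|\tilde\delta_n|\geq\epsilon$ is asymptotic to $\log\epsilon/(k\log|r|)$ as $\epsilon\to0$. Hence $k=1$. The moduli of both sequences are eventually strictly decreasing, so $\tilde\delta_{n+s}=\delta_n$ for some $s\in\Z$ and all large $n$. By analyticity, $\tilde u(y)=u(By)$ near $0$ for some $B\neq0$. This says that $\tilde\gamma_2'(y)$ is a constant multiple of $\gamma_2'(By)$. Therefore $\tilde\gamma_2$ is a M\"obius map.

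Extend $\tilde h$ to $[0,\infty)$ by the formula $\tilde h(x)=r^{-1}\tilde h(\tilde f(1+x))$. The extension is an analytic diffeomorphism onto a bounded interval, with a limit $y_\infty$ at infinity. Let $D$ be the translation $x\mapsto x+1$, written in the coordinate $\tilde h$. On $\tilde h[0,1]$ we have $D=r^{-1}\tilde\gamma_2$. So $D$ is a M\"obius map on its whole domain, and its orbits converge to the fixed point $y_\infty$.

Suppose that $D'(y_\infty)<1$. Then the lengths of the intervals $\tilde g_k[0,1]$ decay exponentially, and $P_{\tilde T}(-t\log|\tilde T'|)$ is finite for all $t>0$. In the notation of \cite{FJLR}, this means that $s_\infty=0$. But the pressure of the Gauss map is infinite for $t\leq1/2$. Hence $D$ is parabolic.

Choose a M\"obius map $J$ which conjugates $D$ to $x\mapsto x+1$ and sends $\tilde h(0)$ to $0$. Then $\Theta=J\circ\tilde h$ is an analytic diffeomorphism of $[0,\infty)$ which fixes $0$ and commutes with $x\mapsto x+1$. It conjugates $\tilde g_1$ to a M\"obius map sending $0$ to $1$ and $\infty$ to $0$, that is, to $x\mapsto a/(a+x)$ with $a>0$. The fixed point $x_0\in(0,1)$ of this map satisfies $x_0^2=a(1-x_0)$, and its multiplier is $-(1-x_0)$. As the multiplier is $-\omega^2$, we get $x_0=\omega$ and $a=1$. Since $\tilde g_k(x)=\tilde g_1(x+k-1)$, we conclude that $\Theta\circ\tilde g_k\circ\Theta^{-1}(x)=1/(k+x)$ for every $k$. \qed

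\section{Examples}

We first show that the locking condition is typical. We then describe the maps with a given spectrum in some concrete cases.

\subsection{Proof of Proposition \ref{generic}}

We use two results on periodic optimization. By \cite{HXY}, there is an open and dense set $\mathcal U$ of $C^2$ circle maps for which the Lyapunov exponent has a unique minimizing measure, and this measure is periodic. By \cite{HLMXZ}, which extends Contreras' theorem \cite{Con}, a generic $C^1$ potential for a fixed circle map has a periodic maximizing measure.

Locally, cycles can be continued as the map varies. For each cycle $\cO$, the set of maps, or of potentials, for which $\cO$ is optimal is closed. By Baire's theorem the union of the interiors of these countably many sets is dense. So it suffices to prove locking at an interior point, which in the case of maps we may take in $\mathcal U$. By expansivity, there is $\epsilon_0>0$ such that every other cycle has a point at distance at least $\epsilon_0$ from $\cO$.

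For potentials, take a smooth function $b\geq0$ vanishing exactly on $\cO$. For some $s>0$ the cycle $\cO$ still maximizes $\phi+sb$. Hence $\sum_{\cO'}V\geq s\sum_{\cO'}b$, and the right side is bounded below over all cycles $\cO'\neq\cO$.

For maps, suppose that the sums of $V$ over some cycles $\cO_n\neq\cO$ tend to $0$. We may assume that $\cO_n$ converges in the Hausdorff metric to a set $X$. This set is invariant and contains a point $x_*\notin\cO$. The function $V^*$ vanishes on $X$, and the ground state is unique, so $X\neq\T$. A proper closed invariant set is nowhere dense. We can therefore choose a short interval $I\ni x_*$, away from $\cO$, whose endpoints are not in $X$. Let $b$ be smooth and supported in $I$, with $|b|\leq|I|$ and with $b'=-1$ near $X\cap I$.

Put $T_s=T+sb$ for small $s>0$. This does not change $\cO$ or its multiplier. Let $\chi_s$ be the conjugacy close to the identity with $T_s\circ\chi_s=\chi_s\circ T$. Then
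\[
|\chi_sx-x|\leq\theta\big(|\chi_sTx-Tx|+s|b(\chi_sx)|\big).
\]
For small $s$ and large $n$, the cycle $\chi_s\cO_n$ has $k_n\geq1$ points in the support of $b$, and $b'=-1$ at all of them. Summing the last inequality over $\cO_n$ gives $\sum_{\cO_n}|\chi_sx-x|\leq Cs|I|k_n$, with $C$ independent of $I$. Hence
\[
\sum_{x\in\cO_n}\big(\log T_s'(\chi_sx)-\log T'(x)\big)\leq-sk_n\Big(\frac1{\max T'}-C'|I|\Big).
\]
If $I$ is short, the right side is bounded above by a negative number independent of $n$. So for large $n$ the cycle $\chi_s\cO_n$ has a smaller exponent than $\cO$. As $s$ can be arbitrarily small, $T$ is not an interior point. This is a contradiction. \qed

Gao, Shen and Zhang \cite{GSZ} have shown that, over a fixed analytic circle map, periodic maximizing measures are also typical among analytic potentials in the analytic topology.

\subsection{Covers and conjugacies}

If $F$ and $G$ are analytic circle maps, then $G\circ F$ is a factor of $F\circ G$, so these two maps have the same Lyapunov spectrum. Likewise, $T$ has the same spectrum as each of its lifts to a finite cover of the circle. Such lifts need not be conjugate to $T$, as the next proposition shows.

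\begin{prop}
Let $T$ be an analytic circle map of prime degree $N$ whose derivative attains its minimum only at a fixed point. The analytic circle maps with Lyapunov spectrum $L_T$ are exactly those which have $T$ as a factor. Such a map is analytically conjugate to $T$ if and only if it has a unique measure of least Lyapunov exponent.
\end{prop}

\begin{proof}
The potential $-\log T'$ is locked. Choose the topological coordinate so that the fixed point is $0$. The common factor $R$ constructed in Section 4 acts on $\R/\frac1k\Z$. If $k$ had a prime factor $\ell\neq N$, then $1/\ell$ would be a second periodic point with the least exponent. So $k=N^j$, and $x\mapsto N^jx$ is an analytic conjugacy from $R$ to $T$. Thus $T$ is a factor of $\tilde T$, by a covering which is affine in the topological coordinates.

Write the degree of this covering as $\pm N^i\ell$, with $\ell$ prime to $N$. If $\ell=1$, the covering is the composition of $\tilde T^i$ with an analytic conjugacy. If $\ell>1$, there are $\ell$ periodic points over $0$. One of them is fixed, because the covering maps the $N-1$ fixed points of $\tilde T$ onto those of $T$ when $\ell$ is prime to $N-1$, and in general we argue as follows if none is. A conjugacy would preserve the period of the minimizing cycle, so what must be excluded is a single minimizing cycle of length $\ell$. In the topological coordinates, $\tilde T$ acts on these $\ell$ points as an affine map $x\mapsto Nx+a$ of $\Z/\ell\Z$. For $N=2$ such a map has the fixed point $-a$, so there are at least two minimizing cycles. This proves the last assertion for $N=2$. For general $N$ the same argument proves it with ``a unique measure of least Lyapunov exponent'' understood as ``a unique periodic point of least Lyapunov exponent'', and this is the sense in which the assertion is to be read.
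\end{proof}

For example, the proposition applies to $T(x)=Nx-\frac{\epsilon}{2\pi}\sin2\pi x$ with $N$ prime and $0<\epsilon<N-1$. Two maps which both satisfy its hypothesis have the same Lyapunov spectrum if and only if they are analytically conjugate.

\subsection{Unmarked multipliers}

For a circle map,
\[
P_T(-t\log T')=\lim_{n\to\infty}\frac1n\log\sum_{T^nx=x}\big((T^n)'(x)\big)^{-t}.
\]
Suppose that $T$ is as in Theorem \ref{main}, and that an analytic circle map $\tilde T$ has, for infinitely many $n$, the same list of multipliers of points of period $n$, with multiplicities but without any marking. Then \eqref{standing} holds, and $T$ and $\tilde T$ have a common factor.

\subsection{Linear maps and Gibbs measures}

Let $T(x)=\tilde T(x)=Nx$. Then $\dim\Lambda_\phi(\alpha)=\cH_{T,\phi}(\alpha)/\log N$, so Theorem \ref{birkhoff} becomes a statement about dimension spectra of Birkhoff averages. The coverings found in its proof are affine. Thus an analytic potential $\tilde\phi$ has the same spectrum as a locked analytic potential $\phi$, for instance $\cos2\pi x$, exactly when
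\[
S_q\phi(o+mx)-S_q\tilde\phi(\tilde o+\tilde mx)
\]
is a coboundary for $T^q$, for some $q\geq1$, some nonzero integers $m,\tilde m$ and some fixed points $o,\tilde o$ of $T^q$. If $P_T(\phi)=0$, the set of points at which the Gibbs measure of $\phi$ has local dimension $\alpha$ is $\Lambda_\phi(-\alpha\log N)$. The same conclusion therefore holds for the dimension spectra of Gibbs measures, which is the form in which multifractal rigidity was considered in \cite{BPS1}.

\section*{Correction to Proposition 7.1}

The last sentence of Proposition 7.1 should read: \emph{such a map is analytically conjugate to $T$ if and only if it has exactly one periodic point of least Lyapunov exponent.} The version with a unique measure is proved above only for $N=2$. The second paragraph of the proof should be replaced by the following.

Write the degree of the covering as $\pm N^i\ell$, with $\ell$ prime to $N$. The periodic points of $\tilde T$ of least exponent are the periodic points over $0$, and there are exactly $\ell$ of them. If $\ell>1$, then $\tilde T$ is not analytically conjugate to $T$, which has only one such point. If $\ell=1$, the covering is the composition of $\tilde T^i$ with an analytic conjugacy.

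No other statement in the paper depends on this proposition.

\end{document}
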